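\documentclass{amsart}
\usepackage{amssymb}

\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\N{{\mathbb Z}_{\geq0}}
\newcommand\UHP{{\mathfrak H}}
\newcommand\g{{\mathfrak g}}
\newcommand\ii{{\mathrm i}}
\newcommand\vac{{\mathbf 1}}
\newcommand\bs{{\mathbf s}}
\newcommand\bt{{\mathbf t}}
\newcommand\bu{{\mathbf u}}
\newcommand\be{{\mathbf e}}
\newcommand\Xt{\widetilde X}
\newcommand\id{\operatorname{id}}
\newcommand\wt{\operatorname{wt}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\CB{\operatorname{CB}}
\newcommand\Ell{\operatorname{Ell}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Res{\operatorname*{Res}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
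\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Twisted sectors without $C_2$-cofiniteness]
{Completeness and modular invariance of twisted sectors without
$C_2$-cofiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two basic theorems on the twisted sectors of a vertex operator algebra $V$ are
proved without the $C_2$-cofiniteness condition. If $V$ is simple and $G$ is any
reductive group of automorphisms, then every simple ordinary $V^G$-module lies in
a simple $g$-twisted $V$-module for some $g\in G$, whose semisimple part is unique
up to conjugacy. If $V$ is strongly finitely generated, then a
finite-dimensional twisted Zhu algebra bounds the space of twisted conformal
blocks of controlled growth on elliptic curves. Hence, in the modular invariance
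theorems of Zhu and of Dong, Li and Mason, $C_2$-cofiniteness can be replaced by
strong finite generation.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

A chiral conformal field theory with a symmetry group $G$ can be coupled to a
flat $G$-connection. Kuroki and Takebe \cite{KT} did this for the
Wess-Zumino-Witten model on elliptic curves and showed, at every non-critical
level, that the resulting twisted conformal blocks are covariant under
$SL_2(\Z)$. They asked for a comparison of these blocks with twisted traces and
for a dimension formula. They also proposed to let the connection have regular
singularities, at which twisted modules are inserted (\cite[\S6 and Appendix
C]{KT}).

Twisted modules and twisted conformal blocks make sense for any vertex operator
algebra $V$, but their general theory rests on Zhu's $C_2$-cofiniteness
condition. A simple affine vertex algebra satisfies this condition only at
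non-negative integral levels, and the orbifold $V^G$ of a simple $V$ never
satisfies it if $\dim G>0$. We solve two central problems of the theory without
it.

The first problem is {\em completeness}. Dijkgraaf, Vafa, Verlinde and Verlinde
\cite{DVVV} predicted that the twisted sectors of $V$ contain all irreducible
representations of $V^G$, and the same picture underlies the continuous orbifolds
of \cite{GS}. For finite $G$ it was confirmed by Dong, Ren and Xu \cite{DRX} when
$V^G$ is regular, and by McRae \cite{Mc} within a given vertex tensor category of
$V^G$-modules. Such a category is available for $C_2$-cofinite $V$, because $V^G$
is then $C_2$-cofinite by the theorems of Miyamoto \cite{Mi2} for solvable $G$ and
of Riesen \cite{R} for all finite $G$. For groups of positive dimension we know
only of particular families, such as $W_{1+\infty}$ \cite{KR}, and of results that
assume a tensor category, such as \cite{CKLR}.

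Our main result (Theorem \ref{thm:complete}) is the following. {\em Let $V$ be
simple and let $G$ be a reductive group of automorphisms. Then every simple
ordinary $V^G$-module is contained in a simple $g$-twisted $V$-module for some
$g\in G$, and it determines the conjugacy class of the semisimple part of $g$.} No
rationality, cofiniteness or finite generation is assumed. The twisted module is
a weak one, and it is logarithmic if $g$ is not semisimple. The proof uses no
tensor category. A $V^G$-module defines formal correlation functions of all the
fields of $V$ on the cylinder. Cramer's rule forces these, once their poles are
cleared, to satisfy differential equations with constant coefficients. They are
therefore elementary functions, and the twisted module can be read off from them.

The second problem is {\em modular invariance}. Zhu \cite{Z} proved that the trace
functions of a rational $C_2$-cofinite $V$ span a representation of $SL_2(\Z)$, and
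Dong, Li and Mason \cite{DLM3} proved the twisted version. Miyamoto \cite{Mi1}
removed rationality, and Arakawa and Kawasetsu \cite{AK} treated quasi-lisse
algebras. In all these works a finiteness property of $V/C_2(V)$ supplies a
differential equation. Zhu conjectured that rationality implies
$C_2$-cofiniteness, so that his theorem should hold without the latter. To our
knowledge the conjecture is open; see \cite{SY} for algebras generated in low
weights.

We prove that {\em the theorems of Zhu and of Dong, Li and Mason hold with
$C_2$-cofiniteness replaced by strong finite generation} (Theorem
\ref{thm:blocks} and Corollary \ref{cor:modular}). In particular a strongly
finitely generated rational vertex operator algebra has modular characters and
rational central charge. No closed differential equation is available here. One
relation in the Zhu algebra gives instead an infinite sequence of approximate
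equations, and their errors are small enough for a uniqueness theorem of the type
that Watson \cite{W} proved for asymptotic series.

The paper is arranged as follows. In \S\ref{sec:cyl} we define modules on the
cylinder and identify their monodromy with an element of $G$. Completeness is
proved in \S\ref{sec:complete}. In \S\ref{sec:blocks} we introduce twisted
conformal blocks on elliptic curves with a growth condition, and in
\S\ref{sec:modular} we determine them. These two sections do not depend on
\S\ref{sec:complete}. Appendix \ref{app:bounds} contains estimates for modes, and
Appendix \ref{app:laplace} the uniqueness lemma.

\section{Twisted modules on the cylinder}
\label{sec:cyl}

Throughout, $V=\bigoplus_{n\geq0}V_n$ is a vertex operator algebra over $\C$ with
$V_0=\C\vac$, $\dim V_n<\infty$, conformal vector $\omega$ and fields
$Y(a,z)=\sum a_{(l)}z^{-l-1}$. We use locality and associativity freely
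\cite{LL}. For $f$ meromorphic near $0$ we put
$a[f]:=\Res_{z=0}f(z)Y(a,z)$.

\subsection{Multivalued modules}

For a vector space $N$, let $N\{z\}$ be the space of finite sums of formal series
$z^re^{\lambda z}\sum_{j\geq0}y_je^{jz}$ with $r\in\N$, $\lambda\in\C$, $y_j\in N$.
Define $N\{z_1,\dots,z_k\}$ in the same way. The shifts $z_i\mapsto z_i+2\pi\ii$ act
on it. The substitution $z_i=w+x_i$ maps it to $N\{w\}[[x_1,\dots,x_k]]$. This
map is injective, because the terms with a given total exponent form an
exponential polynomial.

\begin{defn}
A {\em multivalued $V$-module} is a vector space $N$ with a linear map
$X(\cdot,z):V\to\Hom(N,N\{z\})$ such that $X(\vac,z)=\id$ and, for $a,b\in V$ and
large $n$,
\begin{align}
 (e^z-e^w)^nX(a,z)X(b,w)&=(e^z-e^w)^nX(b,w)X(a,z),\label{loc}\\
 \bigl[(e^z-e^w)^nX(a,z)X(b,w)\bigr]_{z=w+x}
 &=(e^{w+x}-e^w)^nX(Y(a,x)b,w).\label{ope}
\end{align}
For an automorphism $g$ of $V$, it is a {\em $g$-twisted module} if
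$X(ga,z+2\pi\ii)=X(a,z)$ for all $a$. A {\em module} is a $1$-twisted module.
\end{defn}

\begin{rem}
These are the usual weak twisted modules (\cite{DLM2} for $g$ of finite order,
\cite{H1}, \cite{B} in general), written in the coordinate of the cylinder. The
dictionary is $X(a,z)=Y_N(e^{zL_0}Ra,e^z)$, where $R$ is Zhu's change of
coordinate \cite[\S4.2]{Z}, which commutes with automorphisms. Some authors
exchange $g$ and $g^{-1}$.
\end{rem}

Suppose that $g$ has finite order $T$ and $ga=e^{2\pi\ii\alpha}a$ with
$0\leq\alpha<1$. On a $g$-twisted module we then have
$X(a,z)=\sum_{m\in\alpha+\Z}a_me^{-mz}$, and $\omega_0=L_0-c/24$, where $c$ is the
central charge. Taking residues in \eqref{ope} gives
\begin{gather}
 (L_{-1}a)_m=-ma_m,\qquad
 [a_m,b_n]=\sum_{j\geq0}\frac{m^j}{j!}(a_{(j)}b)_{m+n},\label{comm}\\
 (a[f_\alpha]b)_n=\sum_{m<0}a_mb_{n-m}+\sum_{m\geq0}b_{n-m}a_m,
 \qquad f_\alpha(z):=\frac{e^{\alpha z}}{e^z-1}.\label{normal}
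\end{gather}
A {\em graded} module is one of the form $M=\bigoplus_{n\in T^{-1}\N}M_n$ with
$M_0\neq0$ and $a_mM_n\subset M_{n-m}$.

We need a notation for products of several fields. Let $J_1,\dots,J_k$ be
finite-dimensional subspaces of $V$. Choose even integers $n_{ij}$ large enough
for the locality of $J_i$ with $J_j$, and put
$\Pi(z):=\prod_{i<j}(e^{z_i}-e^{z_j})^{n_{ij}}$. For
$\bt=a^1\otimes\dots\otimes a^k\in J_1\otimes\dots\otimes J_k$ write
$Y(\bt,z):=Y(a^1,z_1)\cdots Y(a^k,z_k)$, define $X(\bt,z)$ likewise, and extend
linearly. Then
\[
 v_\bt(z):=\Pi(z)Y(\bt,z)\vac\in V[[z_1,\dots,z_k]],\qquad
 \Xt(\bt,z):=\Pi(z)X(\bt,z)
\]
are unchanged when factors and variables are permuted together, and $\Xt(\bt,z)$
maps $N$ to $N\{z_1,\dots,z_k\}$. Iteration of \eqref{ope} gives
\begin{equation}
 \Xt(\bt,w+x)=e^{\nu w}X(v_\bt(x),w),\qquad \nu:=\textstyle\sum_{i<j}n_{ij}.
 \label{multi-ope}
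\end{equation}

\subsection{Cramer's rule}
\label{sec:cramer}

In the rest of this section and in \S\ref{sec:complete}, $V$ is simple and $G$ is a
complex reductive group, not necessarily connected, acting faithfully and
rationally on $V$ by automorphisms. Put $W:=V^G$. By the theorem of Dong, Li and
Mason \cite{DLM1}, applied to a maximal compact subgroup, every irreducible
representation of $G$ occurs in $V$. The next lemma and its proof go back to Dong
and Mason \cite{DM}.

\begin{lem}
\label{lem:indep}
Let $c_1,\dots,c_d\in V$ be linearly independent and let $y_1,\dots,y_d$ be vectors
of a multivalued module. If $\sum_lX(c_l,z)y_l=0$, then all $y_l$ vanish. The same
holds for $y_l\in V$ and the fields $Y(c_l,z)$.
\end{lem}
\begin{proof}
By \eqref{ope}, or by associativity in the second case, the tuples $(v_l)$ with
$\sum_lX(v_l,z)y_l=0$ form a submodule of $V^d$. Since $V$ is a simple module with
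only scalar endomorphisms, the components of the elements of a proper submodule
satisfy a fixed non-trivial linear relation. Hence our submodule is $V^d$. Now
take the tuples with one entry $\vac$ and the others zero.
\end{proof}

Let $J\subset V$ be an irreducible $G$-submodule with basis $c_1,\dots,c_d$. Choose
a homogeneous copy of $J^*$ in $V$, with dual basis $c^1,\dots,c^d$. For $b\in V$
put
\[
 \bs:=b\otimes\sum_{\sigma\in S_d}\operatorname{sgn}(\sigma)\,
 c^{\sigma(1)}\otimes\dots\otimes c^{\sigma(d)},
\]
and number the factors $0,1,\dots,d$. Let $\bs^i_{pl}$ be obtained from $\bs$ by
keeping the terms with $\sigma(i)=p$ and replacing their $i$-th factor by $c^l$.
Then $\sum_i\bs^i_{pl}=\delta_{pl}\bs$, and therefore
\begin{equation}
 c_p\otimes\bs=\sum_{i=1}^d\Bigl(\sum_{l=1}^dc_l\otimes\bs^i_{pl}\Bigr).
 \label{cramer}
\end{equation}
The point of this formula is that in the $i$-th summand the factor $J$ and the
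$i$-th factor of $\bs$ form the $G$-invariant tensor $\sum_lc_l\otimes c^l$.
Determinantal identities were applied to orbifolds of free fields by Linshaw
\cite{Lin}.

\begin{lem}
\label{lem:probe}
One can choose $b$ homogeneous so that $\bs$ is $G$-invariant and some Taylor
coefficient of $v_\bs(x)$ is a non-zero multiple of $\vac$.
\end{lem}
\begin{proof}
Write $\bs=b\otimes\delta$. Lemma \ref{lem:indep} and induction on the number of
factors give $Y(\delta,x)\vac\neq0$. Let $y$ be a non-zero coefficient. It is
homogeneous, and $G$ acts on it by the same character as on $\delta$. As $V$ is
simple, it is spanned by the vectors $b_{(l)}y$ (\cite[\S4.5]{LL}). So
$b_{(l)}y=\vac$ for some $l$ and some homogeneous $b$. By complete reducibility we
may assume that $G$ acts on $b$ by the inverse character. The $V_n$-component of
$Y(\bs,x)\vac$ is homogeneous of degree $n-\wt\bs$ in $x$, and it is non-zero for
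$n=0$. Thus the part of lowest degree of $v_\bs(x)$ is a non-zero polynomial
times $\vac$.
\end{proof}

We fix such an $\bs$ for each $J$ and call it the {\em probe} for $J$.

\subsection{Monodromy}

The next proposition replaces the categorical arguments of Kirillov \cite{Ki} and
McRae \cite{Mc}, which identify non-local modules with twisted ones for finite
$G$.

\begin{prop}
\label{prop:monodromy}
Let $N$ be a simple multivalued $V$-module with $X(u,z+2\pi\ii)=X(u,z)$ for all
$u\in W$. Then $N$ is $g$-twisted for a unique $g\in G$. If $M\subset N$ is a
non-zero $W$-submodule, then the conjugacy class of the semisimple part of $g$
depends only on the isomorphism class of $M$.
\end{prop}
\begin{proof}
Take $J$ and $\bs$ as above. By \eqref{multi-ope}, the expansion of
$\Xt(\sum_lc_l\otimes c^l;z,w)$ along the diagonal consists of fields of $W$. So
this operator is invariant under the simultaneous shift of $z$ and $w$ by
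$2\pi\ii$. Apply this to each summand of \eqref{cramer}, with variables $z$ and
$w=(w_0,\dots,w_d)$, and cancel the factors $e^z-e^{w_i}$, which are invertible on
$(N\{z\})\{w\}$. With $\epsilon_i$ the $i$-th unit vector, we get
\[
 X(c_p,z-2\pi\ii)\,\Xt(\bs,w)
 =\sum_lX(c_l,z)\sum_{i=1}^d\Xt(\bs^i_{pl},w+2\pi\ii\epsilon_i).
\]
By \eqref{multi-ope} and Lemma \ref{lem:probe}, one coefficient in the expansion
of $\Xt(\bs,w)$ along the diagonal is a non-zero scalar. Taking that coefficient on
both sides, we find $\gamma_{lp}\in\End N$ such that
\begin{equation}
 X(c_p,z-2\pi\ii)=\sum_lX(c_l,z)\gamma_{lp}.\label{gamma}
\end{equation}
The left-hand side is local with each $X(a,z')$. Hence a power of $e^z-e^{z'}$
kills $\sum_lX(c_l,z)[\gamma_{lp},X(a,z')]$. We cancel it as before, and Lemma
\ref{lem:indep} shows that $\gamma_{lp}$ commutes with $X(a,z')$. Since $N$ is
simple, and thus of countable dimension, $\gamma_{lp}$ is a scalar.

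The map $a\mapsto X(a,z)$ is injective by Lemma \ref{lem:indep}. So
$X(ga,z)=X(a,z-2\pi\ii)$ defines an injective linear map $g:V\to V$ which preserves
every irreducible $G$-submodule. On the isotypic component of type $\chi$ it is
therefore of the form $g_\chi\otimes1$, and the $g_\chi$ define an automorphism of
the forgetful functor on representations of $G$. By \eqref{ope},
$g(a_{(l)}b)=(ga)_{(l)}(gb)$. By Lemma \ref{lem:indep}, the $G$-maps
$J\otimes J'\to V$, $a\otimes b\mapsto a_{(l)}b$, have no common kernel. Hence our
automorphism respects tensor products, and $g\in G$ by Tannaka duality.

We have $\sum_p\bs^i_{pp}=\bs$. So $\tr_Jg=\sum_p\gamma_{pp}$ is computed from
$\Xt(\bs,w)y$, for any non-zero $y\in M$, by a rule independent of $N$. Since
$v_\bs(x)\in W[[x]]$, formula \eqref{multi-ope} shows that $\Xt(\bs,w)y$ has
coefficients in $M$ and is determined by the $W$-module $M$. Thus $M$ determines
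the values of all characters at $g$, and these determine the class of its
semisimple part.
\end{proof}

\section{Completeness of the twisted sectors}
\label{sec:complete}

In this section $M$ is a simple graded $W$-module with $\dim M_0<\infty$. Every
simple ordinary $W$-module is of this kind. We construct a multivalued $V$-module
containing $M$ from its correlation functions.

\subsection{Correlation functions}

Let $E:V\to W$ be the $G$-invariant projection. It commutes with $u_{(l)}$ for
$u\in W$. From now on the spaces $J_i$ are irreducible $G$-submodules, and the
exponent $n_{ij}$ is chosen to depend only on the pair $J_i,J_j$. For $\ell\in\N$
and $\varphi\in M_\ell^*$, define $P_\bt(z)\in M_0^*[[z_1,\dots,z_k]]$ by
\[
 P_\bt(z)\,e:=\varphi\bigl((Ev_\bt(z))_{-\ell}\,e\bigr),\qquad e\in M_0.
\]
For $G$-invariant $\bt$ we also put
$U_\bt(z):=v_\bt(z)_0|_{M_0}\in(\End M_0)[[z]]$.

\begin{lem}
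\label{lem:neutral}
Let $\bt=\bt'\otimes\bt''$, where $\bt'$ is $G$-invariant. Denote the variables of
$\bt'$ by $x_i$ and those of $\bt''$ by $z_p$. Then $P_\bt(x+y,z)$, where $y$ is
added to every $x_i$, is a polynomial in $e^y$. One of its coefficients is
\begin{equation}
 \exp\Bigl(\sum_pn_pz_p\Bigr)P_{\bt''}(z)\,U_{\bt'}(x),
 \qquad n_p:=\sum_in_{ip}.\label{cluster}
\end{equation}
\end{lem}
\begin{proof}
Put $Q:=\prod_{i,p}(e^{x_i+y}-e^{z_p})^{n_{ip}}$, and let $\nu$ be the sum of the
exponents within $\bt'$. Since $v_{\bt'}(x)\in W[[x]]$, associativity gives
\begin{equation}
 Ev_\bt(x+y,z)=e^{\nu y}\,Q\;Y(v_{\bt'}(x),y)\,Ev_{\bt''}(z)
 \quad\text{in }W((y))[[x,z]].\label{assoc}
\end{equation}
Let $u,v\in W$. By \eqref{loc} and \eqref{ope} for $M$, the series
$\varphi((Y(u,y)v)_{-\ell}e)$ is the Laurent expansion of a rational function of
$e^y$ whose only pole in $\C^\times$ is at $1$. Its expansions at $e^y=\infty$ and at
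$e^y=0$ are
\[
 \sum_{m\geq-\ell}e^{-my}\varphi(u_mv_{-\ell-m}e)\qquad\text{and}\qquad
 \sum_{m\leq0}e^{-my}\varphi(v_{-\ell-m}u_me).
\]
So it has degree at most $\ell$ at infinity and takes the value
$\varphi(v_{-\ell}u_0e)$ at $e^y=0$. By \eqref{assoc}, each Taylor coefficient in
$(x,z)$ of $e^{-\nu y}P_\bt(x+y,z)e$ is a rational function of $e^y$ of degree at
most $\ell+\sum_pn_p$, with no finite pole except possibly $1$. It is also a power
series in $y$, and hence it is a polynomial in $e^y$. Evaluation at $e^y=0$ gives
\eqref{cluster}.
\end{proof}

\subsection{Differential equations with constant coefficients}

The following proposition is the key step. Its uniformity in the other factors
of $\bt$ is what will make the fields on our module lower truncated.

\begin{prop}
\label{prop:exp}
Every $P_\bt$ is an exponential polynomial. For each irreducible $J\subset V$ there
are a finite set $\Lambda_J\subset\C$ and an integer $d_J$ with the following
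property. For all $\varphi$, and all $\bt$ whose $p$-th factor is $J$, the variable
$z_p$ enters $P_\bt$ only through the functions $z_p^re^{\lambda z_p}$ with $r<d_J$ and
$\lambda\in\Lambda_J+\N$.
\end{prop}
\begin{proof}
Let $\bs$ be the probe for $J$, with variables $x_0,\dots,x_d$. By \eqref{cramer},
$\bs\otimes\bt=\sum_{i=1}^d\bt_i$, where in $\bt_i$ the $i$-th factor of $\bs$ and the
$p$-th factor of $\bt$ form an invariant tensor. By Lemma \ref{lem:neutral},
$P_{\bt_i}$ is killed by $\prod_{r=0}^K(\partial_{z_p}+\partial_{x_i}-r)$ for large
$K$. Hence $P_{\bs\otimes\bt}$ is killed by
\[
 \Theta:=\prod_{i=1}^d\prod_{r=0}^K(\partial_{z_p}+\partial_{x_i}-r).
\]
Now apply Lemma \ref{lem:neutral} with $\bt'=\bs$. The operator $\Theta$ commutes
with the shift of $x$ by $y$ and with taking a coefficient in $e^y$. Therefore
\begin{equation}
 \Theta\bigl(P(z)U_\bs(x)\bigr)=0,\qquad
 P(z):=\exp\Bigl(\sum_jn_jz_j\Bigr)P_\bt(z).\label{theta}
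\end{equation}
As a polynomial in $\partial_{z_p}$, the operator $\Theta$ is monic, say of degree
$m$. By Lemma \ref{lem:probe}, some Taylor coefficient of $U_\bs(x)$ is a non-zero
scalar. The same coefficient of \eqref{theta} is an equation
\[
 \partial_{z_p}^mP=\sum_{r<m}(\partial_{z_p}^rP)B_r,\qquad B_r\in\End M_0.
\]
Since $\dim M_0<\infty$, a non-zero polynomial in $\partial_{z_p}$ kills $P$, and
hence one kills $P_\bt$. This holds for every $p$, so $P_\bt$ is an exponential
polynomial.

In particular $U_\bs$ is an exponential polynomial, since its entries are among
the $P_\bs e$. Write $U_\bs=\sum_\eta U^\eta$, where $U^\eta$ is $e^{\sum\eta_ix_i}$ times
a polynomial of degree less than $d_0$. Let $P^\lambda$ be the component of $P$ in
the generalized $\lambda$-eigenspace of $\partial_{z_p}$. Then $\Theta$ kills each
$P^\lambda U^\eta$. On this component the factor $\partial_{z_p}+\partial_{x_i}-r$ is
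invertible unless $r=\lambda+\eta_i$. So $P^\lambda U^\eta$ is killed by
\[
 \prod_{1\leq i\leq d,\ \lambda+\eta_i\in\N}
 \bigl((\partial_{z_p}-\lambda)+(\partial_{x_i}-\eta_i)\bigr).
\]
If $\lambda+\eta_i\notin\N$ for all $\eta$ and $i$, it follows that $P^\lambda U_\bs=0$,
and so $P^\lambda=0$. In any case $(\partial_{x_i}-\eta_i)^{d_0}U^\eta=0$, and
$\xi+\xi'$ divides $\xi^{d_0}-(-\xi')^{d_0}$. Hence $(\partial_{z_p}-\lambda)^{dd_0}$
kills $P^\lambda U_\bs$, and so it kills $P^\lambda$. The numbers $\eta_i$, $d$, $d_0$
and $n_p$ depend only on $J$. We may therefore take
$\Lambda_J=\{-\eta_i-n_p\}$ and $d_J=dd_0$.
\end{proof}

\subsection{Construction of the twisted module}

Fix a non-zero $e\in M_0$. The meromorphic function
$F^\varphi_\bt(z):=P_\bt(z)e/\Pi(z)$ is the continuation of
$\varphi((EY(\bt,z)\vac)_{-\ell}e)$. So it extends linearly to all
$\bt\in V^{\otimes k}$, and it is symmetric in the pairs $(a^i,z_i)$.

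Let $\mathcal T$ be the free associative algebra on symbols $a(\lambda,r)$, linear in
$a\in V$, with $\lambda\in\C$ and $r\in\N$. Put
$X(a,z):=\sum a(\lambda,r)z^re^{\lambda z}$. Define linear forms $\pi_\varphi$ on
$\mathcal T$ by
\[
 \pi_\varphi(X(\bt,z)):=\text{the expansion of $F^\varphi_\bt(z)$ in the domain }
 \Re z_1>\dots>\Re z_k.
\]
Let $\mathcal N$ be the quotient of $\mathcal T$ by the left ideal of those $y$ for
which $\pi_\varphi(\mathcal Ty)=0$ for all $\ell$ and $\varphi$. The class $\be$ of $1$
generates $\mathcal N$. It is non-zero because $\pi_\varphi(1)=\varphi(e)$ for
$\ell=0$.

\begin{lem}
\label{lem:N}
The space $\mathcal N$ is a multivalued $V$-module on which the fields of $W$ are
$2\pi\ii$-periodic. There is a homomorphism of $W$-modules $M\to\mathcal N$ sending
$e$ to $\be$.
\end{lem}
\begin{proof}
An identity in $\mathcal N$ can be tested by multiplying on the left by an
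arbitrary $X(\bt',w)$ and applying $\pi_\varphi$. From $\Pi(z)X(\bt,z)\be$ this
produces $P_{\bt'\otimes\bt}(w,z)e$ times the expansions of negative powers of
$e^{w_i}-e^{w_j}$ and $e^{w_i}-e^{z_p}$. These expansions contain only non-negative
integral powers of $e^{z_p}$. By Proposition \ref{prop:exp}, whose constants do
not depend on $\bt'$ or $\varphi$, we conclude that
\[
 X(\bt,z)\be\in\Pi(z)^{-1}\mathcal N\{z_1,\dots,z_k\}.
\]
Here $\Pi^{-1}$ is a monomial times a power series in the $e^{z_{p+1}-z_p}$. Only
finitely many of its terms contribute to a given monomial in $z_2,\dots,z_k$.
Hence $X(a,z)y\in\mathcal N\{z\}$ for all $y\in\mathcal N$.

The equality $X(\vac,z)=\id$ is clear. Locality \eqref{loc} follows from the
symmetry of $F^\varphi_\bt$, since exchanging two adjacent variables $z,w$ affects
only the expansion of the factor $(e^z-e^w)^{-n}$. Associativity in $V$ gives
\[
 F^\varphi_{\cdots\otimes a\otimes b\otimes\cdots}(\dots,w+x,w,\dots)
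 =\sum_lx^{-l-1}F^\varphi_{\cdots\otimes a_{(l)}b\otimes\cdots}(\dots,w,\dots)
\]
near the origin, and hence, coefficientwise in $x$, everywhere. Multiplying by
$(e^{w+x}-e^w)^n$ and expanding, we obtain \eqref{ope}. Lemma \ref{lem:neutral}
with $\bt'=u\in W$ shows that $X(u,z)$ is periodic.

Let $\bu\in W^{\otimes r}$. We have $EY(\bu,w)v_\bt(z)=Y(\bu,w)Ev_\bt(z)$. So, by
\eqref{multi-ope} for $M$, the Taylor expansion of
$\Pi(z)F^\varphi_{\bt\otimes\bu}(z,w)$ at $z=0$, for $0>\Re w_1>\dots>\Re w_r$, is
\[
 \varphi\bigl(X(Ev_\bt(z),0)\,X(\bu,w)\,e\bigr),
\]
where $\varphi$ is extended by zero to the other degrees. Suppose that a polynomial
$\rho$ in the modes of $W$ kills $e$. Then $\Pi(z)\pi_\varphi(X(\bt,z)\rho)$ is an
exponential polynomial with zero Taylor series. Hence $\pi_\varphi(X(\bt,z)\rho)=0$
for all $\bt$ and $\varphi$, that is, $\rho\,\be=0$. As $e$ generates $M$, the
homomorphism exists.
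\end{proof}

\begin{thm}
\label{thm:complete}
Let $V$ be a simple vertex operator algebra with $V=\bigoplus_{n\geq0}V_n$ and
$V_0=\C\vac$, and let $G$ be a reductive group of automorphisms of $V$. Let $M$ be a
simple graded $V^G$-module with $\dim M_0<\infty$. Then $M$ is a $V^G$-submodule of a
simple $g$-twisted $V$-module for some $g\in G$. The conjugacy class of the
semisimple part of $g$ is determined by $M$.
\end{thm}
\begin{proof}
Since $\mathcal N$ is generated by $\be$, it has a simple quotient $N$, in which
$\be$ remains non-zero. The map $M\to N$ given by Lemma \ref{lem:N} is non-zero and
hence injective. Now apply Proposition \ref{prop:monodromy}.
\end{proof}

\begin{example}
Let $V=L_k(\g)$ be the simple affine vertex algebra at any non-zero, non-critical
level, and let $G$ be a reductive subgroup of $\operatorname{Aut}\g$. For
$\g=sl_N$ one may take $PGL_N$, or the subgroup $(\Z/N\Z)^2$ used in \cite{KT}. A
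$g$-twisted module is a smooth module over the affine Lie algebra of sections of
the flat $\g$-bundle with monodromy $g$ on the punctured disc. So the local
sectors of the twisted Wess-Zumino-Witten models with monodromy in $G$ contain
all simple ordinary modules of $L_k(\g)^G$.
\end{example}

\begin{example}
Let $H\subset V$ be a non-degenerate Heisenberg subalgebra whose zero modes
integrate to an algebraic torus $G$ of automorphisms, and let $C$ be its
commutant. Then $V^G=H\otimes C$. The elements of $G$ are inner, so Li's operator
\cite{Li} removes the twist without changing the action of $C$. Hence every simple
ordinary $C$-module occurs in a simple weak $V$-module. In \cite{CKLR} such
liftings are obtained assuming a vertex tensor category of $C$-modules.
\end{example}\section{Twisted conformal blocks on elliptic curves}
\label{sec:blocks}

From here on $V$ is strongly finitely generated, and it need not be simple. We fix
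commuting automorphisms $g,h$ of finite order and let $T$ be the order of $g$. An
{\em eigenvector} means a homogeneous $a\in V$ with $ga=\theta a$ and $ha=\mu a$ for
some scalars $\theta,\mu$. The letter $C$ denotes constants that may change from
line to line.

\subsection{Definition and modular transformations}

For $\tau$ in the upper half plane $\UHP$ put $q:=e^{2\pi\ii\tau}$ and $D:=q\,d/dq$. For
an eigenvector $a$, let $\Ell_a(\tau)$ be the space of meromorphic functions with
poles only in $2\pi\ii(\Z+\tau\Z)$ such that
\[
 f(z+2\pi\ii)=\theta f(z),\qquad f(z+2\pi\ii\tau)=\mu f(z).
\]
The products $f(z)a$ are sections of the flat bundle with fibre $V$ and monodromy
$(g,h)$, which generalizes the twisted Lie algebra bundle of \cite{KT}. Put
\[
 \kappa(z):=\frac{e^z}{e^z-1},\qquad
 \zeta_\tau(z):=\kappa(z)+\sum_{n\geq1}
 \bigl(\kappa(z+2\pi\ii n\tau)+\kappa(z-2\pi\ii n\tau)-1\bigr).
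\]
The function $\zeta_\tau$ is $2\pi\ii$-periodic, and
$\zeta_\tau(z+2\pi\ii\tau)=\zeta_\tau(z)-1$.

For a finite set $\Sigma$ of eigenvectors and an integer $s\geq1$, let
$\Omega_s(\Sigma)$ be the set of vectors $a^1_{(l_1)}\cdots a^k_{(l_k)}\vac$ with
$a^i\in\Sigma$ and $k\leq s$, such that each $a^i_{(l_i)}\cdots a^k_{(l_k)}\vac$ has
weight at most $s$. Put $\rho(\tau):=(1+|\tau|^2)/\Im\tau$.

\begin{defn}
The space $\CB(g,h)$ of {\em tempered conformal blocks} consists of the functions
$S(u,\tau)$, linear in $u\in V$ and holomorphic in $\tau\in\UHP$, which satisfy
\begin{align}
 &S(a[f]u,\tau)=0\quad\text{for all eigenvectors $a$ and $f\in\Ell_a(\tau)$},
 \label{ward}\\
 &DS(u,\tau)=S(\omega[\zeta_\tau]u,\tau),\label{flat}
\end{align}
and, for each $\Sigma$ with some constant $C$,
\begin{equation}
 |S(u,\tau)|\leq\exp\bigl(Cs^3+C\rho(\tau)\bigr)
 \quad\text{for all $s\geq1$, $u\in\Omega_s(\Sigma)$, $\tau\in\UHP$}.\label{temp}
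\end{equation}
\end{defn}

The Ward identities \eqref{ward} and the flatness \eqref{flat} are the usual
conditions (\cite{Z}, \cite{KT}, \cite{DLM3}). The growth condition \eqref{temp}
is what will replace $C_2$-cofiniteness.

\begin{prop}
\label{prop:sl2}
Let $\gamma=\bigl(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\bigr)\in SL_2(\Z)$ and
$j:=c\tau+d$. The formula $(S|\gamma)(u,\tau):=S(j^{-L_0}u,\gamma\tau)$ defines an
isomorphism $\CB(g,h)\to\CB(g^ah^{-c},g^{-b}h^d)$.
\end{prop}
\begin{proof}
For homogeneous $v$ we have $j^{-L_0}v[f]=j^{1-\wt v}\,v[f(jz)]\,j^{-L_0}$. The map
$f(z)\mapsto f(jz)$ takes $\Ell_v(\tau)$ for the new pair to $\Ell_v(\gamma\tau)$ for
$(g,h)$. This gives \eqref{ward}. A comparison of poles and periods shows that
\[
 j\,\zeta_\tau(jz)=\zeta_{\gamma\tau}(z)-\frac{cj}{2\pi\ii}\,z+\text{const}.
\]
Now \eqref{flat} follows, since $d(\gamma\tau)/d\tau=j^{-2}$, $\omega[z]=L_0$, and $S$
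vanishes on $\omega[1]V$. Finally $\rho(\gamma\tau)\leq C\rho(\tau)$, and for $n\leq s$ we
have $|j|^{-n}\leq\rho(\tau)^s\leq s!\,e^{\rho(\tau)}$. This gives \eqref{temp}. The
inverse map is given by $\gamma^{-1}$.
\end{proof}

\subsection{Trace functions}
\label{sec:trace}

Let $M$ be a graded $g$-twisted module generated by a finite-dimensional $M_0$, on
which $\omega_0$ acts as a scalar $\lambda_M$. Suppose that $M$ has a graded linear
automorphism $\hat h$ of finite order with $\hat ha_m\hat h^{-1}=(ha)_m$. Put
\[
 S_M(u,\tau):=\tr_M\bigl(u_0\hat h\,q^{\omega_0}\bigr).
\]

\begin{prop}
\label{prop:trace}
This series converges on $\UHP$, and $S_M\in\CB(g,h)$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:norm} and \ref{lem:words}, for $u\in\Omega_s(\Sigma)$ the series is
dominated by
\[
 |q^{\lambda_M}|\sum_nCe^{C\sqrt n}(n+s+2)^{Cs^2}|q|^n.
\]
Using $x^m\leq(2m)!\,e^{\sqrt x}$, we bound this by $\exp(Cs^3+C|\tau|+C/\Im\tau)$. This
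proves convergence and \eqref{temp}.

The remaining argument is standard. Let $a,u$ be eigenvectors. By Lemma
\ref{lem:norm}, the series
\[
 \Phi_+(z):=\tr_M\bigl(X(a,z)X(u,0)\hat hq^{\omega_0}\bigr),\qquad
 \Phi_-(z):=\tr_M\bigl(X(u,0)X(a,z)\hat hq^{\omega_0}\bigr)
\]
converge absolutely for $0<\pm\Re z<2\pi\Im\tau$. After multiplication by a power
of $e^z-1$ they agree degree by degree, by \eqref{loc}, and they converge between
the two strips by the maximum principle. So they are restrictions of one
meromorphic function $\Phi$. By \eqref{ope} its expansion at $0$ is
$S_M(Y(a,z)u,\tau)$. The twist and the cyclicity of the trace give
$\Phi(z)=\theta\Phi(z+2\pi\ii)=\mu\Phi(z+2\pi\ii\tau)$. The residue theorem for $f\Phi$
yields \eqref{ward}. For $a=\omega$, the residue theorem for $\zeta_\tau\Phi$ shows
that $S_M(\omega[\zeta_\tau]u,\tau)$ is the constant Fourier coefficient of $\Phi_+$,
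which is $DS_M(u,\tau)$.
\end{proof}

\section{Modular invariance}
\label{sec:modular}

In this section we study tempered blocks as $\tau\to\ii\infty$ and bound their
number by the twisted Zhu algebra.

\subsection{The twisted Zhu algebra}

For an eigenvector $a$ with $\theta=e^{2\pi\ii\alpha}$, let $\mathcal D_a$ be the space
of functions $e^{\alpha z}R(e^z)$, with $R$ rational, which have poles only in
$2\pi\ii\Z$ and tend to $0$ as $\Re z\to\pm\infty$. Let $O_g$ be the span of all $a[f]u$
with $f\in\mathcal D_a$. In our coordinate, the results of \cite{Z} and
\cite{DLM2} read as follows.
\begin{itemize}
\item $A_g(V):=V/O_g$ is an associative algebra, possibly zero. For $ga=a$ its
product is given by $a*u=a[\kappa]u$ and $u*a=a[\kappa-1]u$. The class of $\omega$ is
central.
\item The map $M\mapsto M_0$, with $u$ acting as $u_0$, is a bijection from simple
graded $g$-twisted modules to simple $A_g(V)$-modules.
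\item If $V$ is {\em $g$-rational}, that is, if all graded $g$-twisted modules are
semisimple, then $A_g(V)$ is finite-dimensional and semisimple.
\end{itemize}
Let $\Tr(g,h)$ be the space of linear forms $\sigma$ on $A_g(V)$ with
$\sigma(a*u)=\sigma(u*ha)$.

Put $t:=e^{2\pi\ii\tau/T}$, and fix a small $t_0>0$. For $F\in\mathcal D_a$ the series
$F^\tau(z):=\sum_{n\in\Z}\mu^{-n}F(z+2\pi\ii n\tau)$ belongs to $\Ell_a(\tau)$. So every
$S\in\CB(g,h)$ satisfies
\begin{equation}
 S(a[F]u,\tau)=S(a[F-F^\tau]u,\tau).\label{period}
\end{equation}
Suppose that $|F(z)|\leq Be^{-|\Re z|/T}$ for $|\Re z|\geq2$; some such $B$ always
exists. Then $F-F^\tau$ is holomorphic in $(z,t)$ for $|z|\leq1$, $|t|<t_0$, and it is
bounded there by $CB|t|$. By Cauchy's estimate,
\begin{equation}
 a[F-F^\tau]=t\sum_{l\geq0}r_l(t)\,a_{(l)},\qquad |r_l(t)|\leq CB,\label{tail}
\end{equation}
with $C$ independent of $F$. The order of the pole of $F$ plays no part in this
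bound.

\subsection{Approximate differential equations}

Assume that $p(\omega)=0$ in $A_g(V)$ for a monic polynomial $p$. We allow $p=1$,
which means $A_g(V)=0$. Put $L:=\omega[\kappa]$. Call an operator on $V$ {\em
bounded} if it is a finite sum of series
\[
 \sum_{l_1,\dots,l_r\geq-1}c_{l_1,\dots,l_r}(t)\,a^1_{(l_1)}\cdots a^r_{(l_r)},
\]
where $r\geq0$, the $a^i$ are eigenvectors, and the coefficients are holomorphic
and uniformly bounded for $|t|<t_0$. Bounded operators form an algebra. It
contains $L$, and $\omega[\zeta_\tau]=L+tB(t)$ with $B$ bounded.

\begin{lem}
\label{lem:K}
There is a bounded operator $K(t)$ such that
$S(p(L)u,\tau)=t\,S(K(t)u,\tau)$ for all $S\in\CB(g,h)$, $u\in V$ and $|t|<t_0$.
\end{lem}
\begin{proof}
Let $a,b$ be eigenvectors with mutually inverse $g$-eigenvalues. The Jacobi
identity gives
\begin{equation}
 (a[f]b)[\kappa]=\sum_{j\geq0}a\Bigl[\frac{(-1)^jf^{(j)}}{j!}\Bigr]\,b[z^j\kappa]
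 -\sum_{j\geq0}b\Bigl[\frac{\kappa(z)f^{(j)}(-z)}{j!}\Bigr]\,a_{(j)}.\label{jacobi}
\end{equation}
If $f\in\mathcal D_a$, the functions in the left factors belong to $\mathcal D_a$ and
$\mathcal D_b$ respectively. If $ga=a$ and $f=\kappa$, the same holds except for the
single term $a[\kappa]b[\kappa]$. By Cauchy's estimate, one constant $B$ in
\eqref{tail} serves for all $j$.

Call an operator $A$ {\em negligible} if $S(Au,\tau)=tS(K(t)u,\tau)$ for all $S$ and
$u$, with $K$ bounded. Negligible operators are stable under right multiplication
by $L$. The Laurent coefficients of $\kappa$ are absolutely summable. So
\eqref{period}, \eqref{tail} and \eqref{jacobi} show that $(a[f]b)[\kappa]$ is
negligible in the first case, and that $(a[\kappa]b)[\kappa]-a[\kappa]b[\kappa]$ is
negligible in the second.

Put $v_0:=\vac$ and $v_{i+1}:=v_i[\kappa]\omega$. By the second case and induction,
$v_i[\kappa]-L^i$ is negligible. Write $p(x)=\sum\beta_ix^i$. The vector
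$v:=\sum\beta_iv_i$ is $g$-invariant and lies in $O_g$. So it is a finite sum of
vectors $a[f]b$ as in the first case, and $v[\kappa]$ is negligible. Hence so is
$p(L)$.
\end{proof}

\begin{prop}
\label{prop:approx}
Put $p_k(x):=\prod_{j=0}^{k-1}p(x-j/T)$. For $S\in\CB(g,h)$ and $u\in V$ there is a
constant $C$ such that
\[
 |p_k(D)S(u,\tau)|\leq\exp\bigl(Ck^3+C\rho(\tau)\bigr)\,|t|^k
 \qquad\text{for $k\geq1$, $|t|\leq t_0/2$.}
\]
\end{prop}
\begin{proof}
Let $v(t)$ be holomorphic with values in a finite-dimensional subspace of $V$. By
\eqref{flat}, $DS(v(t),\tau)=S(\nabla v(t),\tau)$, where
$\nabla:=L+t\bigl(B(t)+T^{-1}d/dt\bigr)$. We have $p(\nabla)=p(L)+tQ$, where $Q$ is a
polynomial in bounded operators and $d/dt$. Put $\mathcal K:=K+Q$. Lemma
\ref{lem:K} gives $p(D)S(v,\tau)=tS(\mathcal Kv,\tau)$. Since $(D-j/T)t^j=t^jD$, it
follows by induction that
\[
 p_k(D)S(u,\tau)=t^k\,S(\mathcal K^ku,\tau).
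\]
We may assume that $u$ is an eigenvector. Let $\Sigma$ contain $u$ and the
eigenvectors occurring in $\mathcal K$. A mode $a_{(l)}$ with $l\geq-1$ raises the
weight by at most $\wt a$. So $\mathcal K^ku$ is a linear combination of elements
of $\Omega_{Ck}(\Sigma)$. There are at most $Ck$ bounded factors, and each multiplies
the sum of the absolute values of the coefficients by at most $(Ck)^C$. There are
at most $Ck$ derivatives, and each multiplies it by at most $Ck$, by Cauchy's
estimate on discs whose radii decrease from $t_0$ to $t_0/2$ in equal steps. So
this sum is at most $(Ck)^{Ck}$ for $|t|\leq t_0/2$, and \eqref{temp} completes the
proof.
\end{proof}

\subsection{The space of tempered blocks}

\begin{thm}
\label{thm:blocks}
Let $V=\bigoplus_{n\geq0}V_n$, $V_0=\C\vac$, be a strongly finitely generated vertex
operator algebra, and let $g,h$ be commuting automorphisms of finite order.
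\begin{enumerate}
\item If $\omega$ is algebraic in $A_g(V)$, for instance if $\dim A_g(V)<\infty$, then
\[
 \dim\CB(g,h)\leq\dim\Tr(g,h).
\]
\item If $A_g(V)$ is finite-dimensional and semisimple, then the trace functions
$S_M$ of the $h$-stable simple graded $g$-twisted modules form a basis of
$\CB(g,h)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Choose $x_0$ with $e^{-x_0/T}\leq t_0/2$. For $S\in\CB(g,h)$ and $u\in V$ put
\[
 \phi_u(x):=S\Bigl(u,\frac{\ii(x_0+x)}{2\pi}\Bigr),\qquad
 \hat\phi_u(\lambda):=\int_0^\infty\phi_u(x)e^{\lambda x}\,dx.
\]
In this variable $t=e^{-(x_0+x)/T}$ and $D=-d/dx$. On each sector
$|\arg x|\leq\vartheta<\pi/2$ we have $\rho(\tau)\leq C(1+|x|)$. So, by \eqref{temp} and
Proposition \ref{prop:approx}, Lemma \ref{lem:laplace} applies to $\phi_u$. Thus
$\hat\phi_u$ is meromorphic, with poles in $p^{-1}(0)+T^{-1}\N$. Enumerate this set
as $\lambda_1,\lambda_2,\dots$ with non-decreasing real parts. Let $\mathcal F^j$ be the
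space of those $S$ for which no $\hat\phi_u$ has a pole at
$\lambda_1,\dots,\lambda_{j-1}$. The second assertion of Lemma \ref{lem:laplace} gives
$\bigcap_j\mathcal F^j=0$.

Let $S\in\mathcal F^j$, and put $\sigma(u):=\Res_{\lambda=\lambda_j}\hat\phi_u$. If $v(t)$ is
holomorphic with values in a finite-dimensional subspace, then the transform of
$tS(v(t),\tau)$ is regular at $\lambda_j$. Indeed, expand $tv(t)$ to a high order in
$t$. A term $t^mv_m$, $m\geq1$, contributes a multiple of
$\hat\phi_{v_m}(\lambda-m/T)$, which is regular at $\lambda_j$. The remainder
contributes an integral which converges near $\lambda_j$.

We apply this remark three times. First, \eqref{period} and \eqref{tail} show
that $\sigma$ vanishes on $O_g$. Second, if $ga=a$, then the function
\[
 \sum_{n\in\Z}\mu^{-n}\bigl(\kappa(z+2\pi\ii n\tau)-\kappa(z+2\pi\ii(n+1)\tau)\bigr)
 =\kappa(z)-\mu(\kappa(z)-1)+O(t)
\]
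lies in $\Ell_a(\tau)$. Hence $\sigma(a*u)=\mu\sigma(u*a)$, that is, $\sigma\in\Tr(g,h)$.
Third, by \eqref{flat} the functions $\hat\phi_{Lu}$ and $\lambda\hat\phi_u$ have the
same principal part at $\lambda_j$. So the principal part of $\hat\phi_u$ is the
finite sum
\[
 \sum_{r\geq0}\sigma\bigl((L-\lambda_j)^ru\bigr)(\lambda-\lambda_j)^{-r-1}.
\]
Therefore $\sigma=0$ implies $S\in\mathcal F^{j+1}$. Moreover $A_g(V)$ is the direct sum
of the generalized eigenspaces of $L$, and $\sigma$ vanishes on those with
eigenvalue other than $\lambda_j$. Thus the quotients $\mathcal F^j/\mathcal F^{j+1}$
embed into independent subspaces of $\Tr(g,h)$, and only finitely many of them are
non-zero. This proves (1).

(2) An element of $\Tr(g,h)$ vanishes on each simple factor of $A_g(V)$ that is
moved by $h$. On a factor $\End M_0$ fixed by $h$ it is a multiple of
$\tr_{M_0}(u_0\hat h)$. Here $\hat h$ exists on the corresponding simple module $M$,
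and Schur's lemma allows us to normalize it to have finite order. So
$\dim\Tr(g,h)$ is the number of $h$-stable simple modules. Their trace functions
lie in $\CB(g,h)$ by Proposition \ref{prop:trace}. They are linearly independent,
since their leading coefficients $\tr_{M_0}(u_0\hat h)$ are. Now use (1).
\end{proof}

Together with Proposition \ref{prop:sl2}, this gives the following.

\begin{cor}
\label{cor:modular}
Let $V$ be strongly finitely generated, and let $\Gamma$ be a finite group of
automorphisms such that $V$ is $g$-rational for every $g\in\Gamma$. Let $g,h\in\Gamma$
commute, and let $M$ be an $h$-stable simple graded $g$-twisted module. For
$\gamma=\bigl(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\bigr)\in SL_2(\Z)$ there
are constants $\gamma_{M,M'}$ such that
\[
 S_M\Bigl(u,\frac{a\tau+b}{c\tau+d}\Bigr)
 =(c\tau+d)^n\sum_{M'}\gamma_{M,M'}\,S_{M'}(u,\tau)
 \qquad(u\in V_n,\ n\geq0),
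\]
where $M'$ runs over the $g^{-b}h^d$-stable simple graded $g^ah^{-c}$-twisted
modules.
\end{cor}

\begin{cor}
\label{cor:more}
Let $V$ be strongly finitely generated and let $g$ have finite order.
\begin{enumerate}
\item If $V$ is rational, then the characters of its simple modules span a
representation of $SL_2(\Z)$, and the central charge and all conformal weights
are rational numbers.
\item If $\dim A_1(V)<\infty$, then the characters of the simple graded modules lie
in a finite-dimensional $SL_2(\Z)$-invariant space of functions.
\item If $V$ is rational and $g$-rational, then there are as many simple graded
$g$-twisted modules as $g$-stable simple graded modules.
\item In every case $V$ has a simple graded $g$-twisted module.
\end{enumerate}
\end{cor}
\begin{proof}
For the first claim of (1) and for (2), put $g=h=1$ and $u=\vac$. By a theorem of
Anderson and Moore (\cite{AM}, see also \cite{DLM3}), if finitely many non-zero
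holomorphic functions in $\bigcup_\lambda q^\lambda{\mathbb Q}[[q]]$ span an
$SL_2(\Z)$-invariant space, then their exponents are rational. This gives the
rest of (1). Proposition \ref{prop:sl2} gives $\CB(1,g^{-1})\cong\CB(g,1)$, which
implies (3). The first of these spaces contains $S_V\neq0$. So $A_g(V)\neq0$ by
Theorem \ref{thm:blocks} (1), and (4) follows.
\end{proof}

\begin{rem}
For $C_2$-cofinite $V$ these statements are contained in \cite{Z}, \cite{DLM3} and
\cite{Mi1}. For the existence statement (4), see also Huang \cite{H2}, who
approaches it through a universal construction.
\end{rem}

\section{Concluding remarks}

We close with three questions that the methods above leave open.

\subsection*{Zhu's conjecture}
We have not shown that a rational vertex operator algebra is $C_2$-cofinite, or
even strongly finitely generated. Strong finite generation was used only in
Appendix \ref{app:bounds}, to show that trace functions converge and are
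tempered.

\subsection*{Irregular singularities}
The hypothesis $\dim M_0<\infty$ in Theorem \ref{thm:complete} was used only to
pass from a matrix differential equation to a scalar one. For weak $V^G$-modules
with no lowest weight one expects twists by connections with irregular
singularities. Lemma \ref{lem:neutral} does not cover them.

\subsection*{Higher genus}
Theorem \ref{thm:complete} suggests that the conformal blocks of $V^G$ on any curve
are assembled from the twisted conformal blocks of $V$ over all flat
$G$-connections. Our equations have constant coefficients because the cylinder is
a group, so a proof would need a further idea.

\appendix

\section{Estimates for modes}
\label{app:bounds}

Let $M$ and $\hat h$ be as in \S\ref{sec:trace}. In proving estimates for a finite
set $\Sigma$ of eigenvectors we may enlarge it and discard multiples of $\vac$. So we
assume that $\Sigma$ strongly generates $V$ and consists of vectors of positive
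weight. Put $M_{\leq n}:=\bigoplus_{m\leq n}M_m$.

\begin{lem}
\label{lem:norm}
We have $\dim M_n\leq Ce^{C\sqrt n}$. For each $n\geq2$ there is an $\hat h$-invariant
norm on $M_{\leq n}$ such that $\|a_my\|\leq n^C\|y\|$ whenever $a\in\Sigma$, $y$ is
homogeneous, and $y,a_my\in M_{\leq n}$. Here $C$ does not depend on $n$.
\end{lem}
\begin{proof}
This is the usual straightening argument, with the coefficients counted. A {\em
monomial} is an expression $a^1_{m_1}\cdots a^k_{m_k}e$, with $a^i\in\Sigma$ and $e$ in a
fixed $\hat h$-eigenbasis of $M_0$, which passes only through degrees at most $n$.
Its {\em size} is $\sum_i\wt a^i$. It is {\em negative} if all $m_i<0$, in which
case $k\leq Tn$.

Fix an eigenvector $c\in V_\Delta$. Between degrees at most $n$, each $c_m$ is a linear
combination of products of modes of $\Sigma$ which have size at most $\Delta$ and pass
only through degrees at most $n$, and the absolute values of the coefficients add
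up to at most $n^C$. This follows by induction on $\Delta$. Indeed, $V_\Delta$ is
spanned by vectors $(L_{-1}^ja)_{(-1)}b$ with $a\in\Sigma$. Such a vector differs from
$(L_{-1}^ja)[f_\alpha]b$ by vectors of lower weight, and \eqref{comm} and
\eqref{normal} apply, with at most $2n+1$ non-zero terms.

Now let $y$ be a negative monomial, let $a\in\Sigma$ and $m\geq0$, and move $a_m$ to the
right in $a_my$. The commutator \eqref{comm} lowers the total weight. So $a_my$ is a
combination of monomials of smaller size than itself, and the absolute values of
the coefficients add up to at most $\Lambda:=n^C$. By induction on the size $d$, it
follows that every monomial of size $d$ equals $\sum c_yy$, where the $y$ are
negative monomials of size $d(y)\leq d$ and
\begin{equation}
 \sum|c_y|\Lambda^{d(y)}\leq\Lambda^d.\label{straight}
\end{equation}
In particular the negative monomials span. They can be reordered modulo monomials
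of smaller size, so $\dim M_n$ is at most $\dim M_0$ times the number of
partitions of $Tn$ with $|\Sigma|$ colours. This proves the first claim.

Define $\|x\|$ as the infimum of $\sum|c_y|\Lambda^{d(y)}$ over all expressions
$x=\sum c_yy$ in negative monomials. It is a norm because there are only finitely
many of these. It is $\hat h$-invariant because $\hat h$ multiplies each monomial
by a root of unity. By \eqref{straight}, $a_m$ has norm at most $\Lambda^{\wt a}$.
\end{proof}

\begin{lem}
\label{lem:words}
For $u\in\Omega_s(\Sigma)$ we have
$|\tr_{M_n}(u_0\hat h)|\leq(n+s+2)^{Cs^2}\dim M_n$.
\end{lem}
\begin{proof}
Put $r:=s+\max_{a\in\Sigma}\wt a$ and $n':=n+sr+2$, and use the norm on $M_{\leq n'}$.
We show by induction on $k$ that, if $u\in\Omega_s(\Sigma)$ has $k$ letters, then its
modes between degrees at most $n'-kr$ have norm at most $(n')^{Cks}$. The lemma
follows, since $k\leq s$.

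Let $u=a_{(l)}v$. We have $a_{(j)}v=0$ for $j\geq r$. By \eqref{comm},
$[a_m,v_{p-m}]$ is a polynomial in $m$ of degree less than $r$, with coefficients
$(a_{(j)}v)_p/j!$. Interpolate at $m=\alpha,\dots,\alpha+r-1$. This expresses each
$(a_{(j)}v)_p$, $j\geq0$, through $r$ commutators, with coefficients at most $r^{Cr}$.
The intermediate degrees exceed the outer ones by at most $r$. This settles the
case $l\geq0$.

If $l=-j-1$, then $j\leq s$. The vector $j!\,u$ differs from $(L_{-1}^ja)[f_\alpha]v$ by
a combination of the vectors $a_{(i)}v$, $0\leq i<r$, with coefficients at most
$r^{Cr}$, and these were just treated. By \eqref{normal}, a mode of
$(L_{-1}^ja)[f_\alpha]v$ is a sum of at most $2n'+1$ products of a mode of $a$ and a
mode of $v$, with coefficients at most $(n')^j$. In both cases the bound is
multiplied by at most $(n')^{Cs}$.
\end{proof}

\section{A uniqueness lemma for Laplace transforms}
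\label{app:laplace}

\begin{lem}
\label{lem:laplace}
Let $p$ be a monic polynomial and $p_k(\lambda)=\prod_{j<k}p(\lambda-j/T)$. Let $\phi$ be
holomorphic for $\Re x>-x_0$, where $x_0>0$, and of exponential type on each sector
$|\arg x|\leq\vartheta<\pi/2$. Suppose that
\[
 |p_k(-d/dx)\phi(x)|\leq\exp(C_0k^3+C_0x-kx/T)\qquad(x\geq0,\ k\geq1).
\]
Then $\hat\phi(\lambda)=\int_0^\infty\phi(x)e^{\lambda x}dx$ extends to a meromorphic
function on $\C$ with poles in $p^{-1}(0)+T^{-1}\N$. If it has no poles, then $\phi=0$.
\end{lem}
\begin{proof}
For $\Re\lambda\ll0$, integration by parts gives
\begin{equation}
 p_k(\lambda)\hat\phi(\lambda)
 =r_k(\lambda)+\int_0^\infty\bigl(p_k(-d/dx)\phi\bigr)(x)\,e^{\lambda x}dx,\label{parts}
\end{equation}
where $r_k$ is a polynomial. The integral converges for $\Re\lambda<k/T-C_0$. This
proves the first assertion.

Suppose that $\hat\phi$ is entire. Given $R\geq1$, take $k=\lceil T(R+C_0+2)\rceil$. The
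polynomial $p_k$ has degree at most $Ck$ and coefficients at most $(Ck)^{Ck}$, and
$|\phi^{(j)}(0)|\leq C^{j+1}j!$. So $|r_k(\lambda)|\leq(Ck)^{Ck}$ for $|\lambda|\leq R+1$, and
the right-hand side of \eqref{parts} is at most $e^{Ck^3}$ there. Some circle about
$0$ with radius in $[R,R+1]$ has distance at least $1/(Ck)$ from all the roots of
$p_k$. On it $|p_k|\geq(Ck)^{-Ck}$. By the maximum principle,
\begin{equation}
 |\hat\phi(\lambda)|\leq e^{CR^3}\qquad\text{for $|\lambda|\leq R$}.\label{order}
\end{equation}
Fix $\vartheta$ with $3\pi/8<\vartheta<\pi/2$. By rotating the ray of integration within
$|\arg x|\leq\vartheta$, we see that $\hat\phi(\lambda)\to0$ as $\lambda\to\infty$ with
$|\arg\lambda|\geq\pi/8$. The remaining sector has opening $\pi/4<\pi/3$. So
\eqref{order} and the Phragm\'en-Lindel\"of principle show that $\hat\phi$ is bounded
there as well. By Liouville's theorem $\hat\phi=0$, and hence $\phi=0$.
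\end{proof}

\end{document}
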